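\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\vol}{{\rm vol}}
\newcommand{\Tmin}{{\rm T_{min}}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\hL}{h_{\rm L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\title[Prescribed exponents, entropies and systole]{Reeb flows with prescribed Lyapunov exponents, entropies and systole}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that on every closed co-oriented contact manifold one can prescribe, exactly and simultaneously, the contact volume, the minimal period, the topological entropy and any simple averaged Lyapunov spectrum of a Reeb flow, provided that the variational inequality holds strictly. The flow can be taken to have an ergodic component of almost full volume. In particular, every pair $0<a<b$ occurs as the Liouville entropy and the topological entropy of a contact form of volume one. This solves the flexibility problem, in the sense of Katok, for these invariants of Reeb flows, up to the boundary of the set of allowed values. The proof first makes the topology of the manifold dynamically negligible, by induction over the bindings of open books, and then inflates a local model whose two entropies almost agree.
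\end{abstract}
\maketitle

\section{Introduction and the results}
Throughout, $(V,\xi)$ is a closed connected co-oriented contact manifold of dimension $2n+1\geq 3$, and all objects are smooth. A \textit{contact form} on $(V,\xi)$ is a 1-form $\alpha$ with kernel $\xi$ that induces the co-orientation. Its \textit{Reeb vector field} $R_\alpha$ spans $\ker d\alpha$ and is normalized by $\alpha(R_\alpha)=1$. The Reeb flow preserves the measure $\alpha\wedge(d\alpha)^n$, whose total mass is the \textit{contact volume} $\vol(\alpha)$.

We consider the following invariants of this flow. The \textit{systole} $\Tmin(\alpha)$ is the least period of a closed orbit. We write $\htop(\alpha)$ for the topological entropy and $\hL(\alpha)$ for the \textit{Liouville entropy}, that is, the entropy of the normalized contact volume. At almost every $x\in V$ the linearized flow on $\xi$ has Lyapunov exponents $\pm\chi_j(x)$, where $\chi_1(x)\geq\dots\geq\chi_n(x)\geq0$. We put $\chi(x)=(\chi_1(x),\dots,\chi_n(x))$ and, for an invariant measurable set $A$,
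$$\Lambda(\alpha,A):=\int_A\chi(x)\,\alpha\wedge(d\alpha)^n\in\R^n.$$
The \textit{averaged Lyapunov spectrum} is $\chi(\alpha):=\Lambda(\alpha,V)/\vol(\alpha)$. On $\R^n$ we always use the norm $|u|=\sum|u_j|$. Pesin's formula and the variational principle give
\begin{equation}\label{var}
|\chi(\alpha)|=\hL(\alpha)\leq\htop(\alpha).
\end{equation}

Katok's flexibility program \cite{BKRH,EK} asks, for a given class of smooth systems, whether general relations such as \eqref{var} are the only restrictions on the dynamical invariants. For the Reeb flows of a fixed contact manifold the question becomes meaningful once the volume is fixed, since multiplying $\alpha$ by a constant rescales time. Our main result answers it.

\begin{thm}\label{main}
Let $(V,\xi)$ be as above. Suppose we are given $\chi=(\chi_1,\dots,\chi_n)$ and numbers $b,T,\varepsilon$ with
\begin{equation}\label{cone}
\chi_1>\dots>\chi_n>0,\qquad b>\chi_1+\dots+\chi_n,\qquad T>0,
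\end{equation}
and $\varepsilon>0$. Then there is a contact form $\alpha$ on $(V,\xi)$ such that
\begin{itemize}
\item $\vol(\alpha)=1$, $\ \chi(\alpha)=\chi$, $\ \htop(\alpha)=b$ and $\Tmin(\alpha)=T$;
\item the Reeb flow is ergodic on an invariant open set of volume greater than $1-\varepsilon$, and $|\chi(x)-\chi|<\varepsilon$ almost everywhere on this set.
\end{itemize}
\end{thm}

We recall what was known. Geodesic flows are Reeb flows, and they do satisfy further restrictions. Katok \cite{K82} proved that the Liouville entropy and the topological entropy of a negatively curved surface lie on opposite sides of the entropy of a constant curvature metric of the same area. Erchenko and Katok \cite{EK} showed that all pairs of positive numbers satisfying these inequalities strictly occur. Bochi, Katok and Rodriguez Hertz \cite{BKRH} prescribed simple Lyapunov spectra for conservative Anosov diffeomorphisms, and they list symplectic systems and flows among the further directions of the program. Erchenko, Vinhage and Yang \cite[Theorem F]{EVY} realized every ratio in $(0,1)$ of the two entropies by volume preserving Anosov flows in dimension three.

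For general contact manifolds, the systole and the topological entropy have been treated separately. Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS1,ABHS2} found forms of volume one with arbitrarily large systole in dimension three, and Sa\u{g}lam \cite{Sa1,Sa2} did so in all dimensions. The result closest to ours is due to Abbondandolo, Alves, Sa\u{g}lam and Schlenk \cite[Theorem 6.1 and Proposition 7.2]{AASS}: every positive number is the topological entropy of a form of volume one. That statement says nothing about the Liouville entropy beyond \eqref{var}. From Theorem \ref{main} and Pesin's formula we get the following strengthening of these results.

\begin{thm}\label{pairs}
For all $0<a<b$ and $T>0$ there is a contact form $\alpha$ on $(V,\xi)$ with
$$\vol(\alpha)=1,\qquad \hL(\alpha)=a,\qquad\htop(\alpha)=b,\qquad\Tmin(\alpha)=T.$$
\end{thm}

By \eqref{var} and Theorem \ref{main}, the set of finite triples $(\chi,\htop,\Tmin)$ of forms of volume one lies between the open cone \eqref{cone} and its closure. We do not decide which boundary points occur. This depends on $(V,\xi)$, as many contact manifolds force $\htop>0$ \cite{MS,ACH}. Nor do we obtain ergodicity on all of $V$.

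The proof rests on two propositions. To state them, call a contact form on $V$ \textit{admissible} if some diffeomorphism pulls it back to a contact form on $(V,\xi)$. It suffices to find an admissible form with the required properties. Put $S^1=\R/\Z$ and $\lambda_0=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$ on $\C^n$. A \textit{periodic tube} of period $P$ over $D$ is an embedded copy of $S^1\times D$ on which
$$\alpha=P\,d\theta+\lambda_0.$$
Here $D\subset\C^n$ is a closed ball or polydisc centred at the origin, and it is a ball unless we say otherwise. We write $\htop(\alpha,A)$ for the entropy of the flow on a compact invariant set $A$.

\begin{prop}\label{collapse}
For every $\delta>0$ there is an admissible form $\alpha$ that has a periodic tube and satisfies
$$\vol(\alpha)\leq\delta,\qquad\htop(\alpha)\leq\delta,\qquad\Tmin(\alpha)\geq1/\delta.$$
\end{prop}

\begin{prop}\label{block}
Let $\cT$ be a periodic tube of period $T_0$ of an admissible form $\alpha$. Let $u=(u_1,\dots,u_n)$ with $u_1\geq\dots\geq u_n\geq0$, and let $v,\delta>0$. Then there are admissible forms $\alpha_t$, $t\in[1/2,1]$, equal to $\alpha$ outside a compact subset of the interior of $\cT$, with the following properties.
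\begin{enumerate}[label={\rm(b\arabic*)}]
\item\label{b1} $|\vol(\alpha_t)-\vol(\alpha)-v|<\delta$, and the closed orbits of $\alpha_t$ in $\cT$ have period at least $T_0$.
\item\label{b2} $\htop(\alpha_1,\cT)<|u|+\delta$ and $\htop(\alpha_t,\cT)<2(|u|+\delta)$.
\item\label{b3} $|\Lambda(\alpha_1,\cT)-vu|<\delta$ and $\Lambda(\alpha_t,\cT)=t^n\Lambda(\alpha_1,\cT)$.
\item\label{b4} The flow of $\alpha_1$ has a non-empty invariant open set $U\subset\cT$ of volume greater than $v-\delta$ on which $|\chi(x)-u|<\delta$ almost everywhere. If $u_n>0$, the flow is ergodic on $U$.
\end{enumerate}
\end{prop}

We also use the elementary Lemma \ref{conelem} below. It allows us, without creating entropy or non-zero exponents, either to add any given amount of volume to a periodic tube without lowering periods, or to lower its least period to any given positive value while decreasing its volume.

\begin{proof}[Proof of Theorem \ref{main}]
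We first fix some constants. Let $e_i=(1,\dots,1,0,\dots,0)$, with $i$ entries equal to $1$. By \eqref{cone}, $\chi=\sum d_ie_i$ with all $d_i>0$. For $\varepsilon',\zeta\in(0,1)$ put
$$v^0=1-\varepsilon',\quad u^0=\frac{1-\zeta}{1-\varepsilon'}\,\chi,\qquad v^i=\frac{16\,n\zeta d_i}{3b},\quad u^i=\frac{b}{4n}\,e_i\quad(1\leq i\leq n).$$
Then $|u^i|\leq b/4$ for $i\geq1$, and
\begin{equation}\label{linear}
v^0u^0+\sum_{i=1}^n\tfrac34\,v^iu^i=\chi.
\end{equation}
Choose first $\varepsilon'<\varepsilon/2$ and then $\zeta$ so small that
$$|u^0|<b,\qquad|u^0-\chi|<\varepsilon/2,\qquad v^1+\dots+v^n<\varepsilon'/2.$$
In what follows $\delta$ is small in terms of all these data.

Take the form of Proposition \ref{collapse}. By Lemma \ref{tubes} its periodic tube contains $n+4$ disjoint periodic tubes. In the first we insert the form $\alpha_1$ of Proposition \ref{block} for $u=(b,0,\dots,0)$ and $v=\delta$. By \ref{b2}, \ref{b4} and Pesin's formula, the topological entropy $h$ of the result is within $\delta$ of $b$. We multiply the whole form by $h/b$. Its topological entropy is now exactly $b$, its volume is $O(\delta)$, and its systole exceeds $T$. The other tubes are still periodic tubes. In the second tube we lower the least period to $T$. For the resulting form, the vector $\Lambda_*=\Lambda(\alpha,V)$ is $O(\delta)$ by \eqref{var}.

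In the next $n+1$ tubes we apply Proposition \ref{block} to the pairs $(u^i,v^i)$, $0\leq i\leq n$, with parameters $t_0=1$ and $t_1,\dots,t_n\in[1/2,1]$. By \ref{b3} the new form has
$$\Lambda(\alpha,V)=\Lambda_*+\Lambda_0+\sum_{i=1}^nt_i^n\Lambda_i,\qquad|\Lambda_i-v^iu^i|<\delta,$$
where the vectors $\Lambda_i$ do not depend on the parameters. The vectors $v^iu^i$, $1\leq i\leq n$, form a basis of $\R^n$. Hence, by \eqref{linear}, the equation $\Lambda(\alpha,V)=\chi$ has a solution with every $t_i^n$ close to $3/4$. We fix this solution.

By \ref{b1} and \ref{b2} the systole is still $T$, the topological entropy is still $b$, and the volume is at most $1-\varepsilon'/2+O(\delta)<1$. In the last tube we add the missing volume, which changes none of $\Tmin$, $\htop$ and $\Lambda(\alpha,V)$. The ergodic set is the set $U$ of \ref{b4} for the pair $(u^0,v^0)$.
\end{proof}

Proposition \ref{collapse} combines known constructions: the induction over bindings of \cite{Sa2,AASS} and, in dimension three, a version of the plug of \cite{ABHS1,ABHS2}. We prove it because we need all of its conclusions for a single form. The main point is Proposition \ref{block}. It starts from disc maps of the type constructed by Katok \cite{K79}, Przytycki \cite{Pr} and Berger and Turaev \cite{BT}. A product of such maps has to be cut off before it can be inserted into $V$, and in the cut-off region we have only a crude entropy bound. We make the return time in this region so large that the crude bound suffices, at the cost of an arbitrarily small amount of volume. This is what allows $\hL/\htop$ to approach $1$.

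\section{Open books and periodic tubes}
We use some standard facts of ergodic theory, see \cite{BP,KH}. By the variational principle, if a compact invariant set is covered by finitely many compact invariant sets, or is partitioned into the levels of a continuous invariant map, then its topological entropy is the supremum of theirs. By Abramov's formula, a suspension of a map $\varphi$ with return time at least $\tau_0$ has topological entropy at most $\htop(\varphi)/\tau_0$. By Pesin's formula, an invariant measurable subset $A$ of a compact invariant set $A'$ satisfies
\begin{equation}\label{pesin}
|\Lambda(\alpha,A)|\leq\vol(A)\,\htop(\alpha,A').
\end{equation}

We next describe the Thurston--Winkelnkemper--Giroux forms. Let $(F,\lambda)$ be the completion of a $2n$-dimensional Liouville domain with contact boundary $(K,\xi_K)$, and let $\psi$ be a compactly supported symplectomorphism of $F$. Any contact form $\sigma$ on $(K,\xi_K)$ identifies the end of $F$ with the end of $(0,\infty)\times K$, so that $\lambda=\rho\sigma$. Choose $\rho_0$ with $\psi={\rm id}$ on $\{\rho\geq\rho_0/2\}$, and put $F_0=F\setminus\{\rho>\rho_0\}$. Fix $\nu:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. For $s>0$, on the mapping torus $[0,1]\times F_0/\big((1,p)\sim(0,\psi(p))\big)$ put
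\begin{equation}\label{torus}
\alpha=dx+s\big(\lambda+\nu(x)(\psi^*\lambda-\lambda)\big).
\end{equation}
Suppose $s\rho_0<1/4$. Let $\mathbb D$ be the disc with area coordinate $I\in[0,1-s\rho_0]$ and angle $x\in S^1$. Glue $\mathbb D\times K$ to the mapping torus by $I=1-s\rho$, and on $\mathbb D\times K$ put
\begin{equation}\label{cap}
\alpha=g(I)\,dx+(1-I)\,\sigma.
\end{equation}
Here $g$ is concave and equals $\min\{2I,1\}$ for $|I-1/2|\geq\eta$, for some $\eta\in(0,1/4)$.

\begin{thm}[Giroux]\label{giroux}
For every $(V,\xi)$ there are $F,\lambda,\psi$ with the following property. For all $\sigma,\rho_0,g$ as above and all sufficiently small $s$, the formulas \eqref{torus} and \eqref{cap} define a contact form on a closed manifold, and the resulting co-oriented contact manifold is contactomorphic to $(V,\xi)$.
\end{thm}

This is the existence of supporting open books together with the uniqueness of the supported contact structure \cite{Gi,ILD}. For the explicit model see \cite[Sections 4.4.2 and 7.3]{Ge} and, for arbitrary $\sigma$, \cite[Section 3]{Sa2}. These references use other coefficients $g\,dx+f\sigma$ in \eqref{cap}. The choice is immaterial by Gray's theorem, since the conditions $f>0$, $f'<0$, $g(0)=0$, $g'(0)>0$, $g'\geq0$ are convex and imply the contact condition.

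We turn to periodic tubes. On $\C^n$ we write $\omega_0=d\lambda_0$, $I_j=\pi|z_j|^2$ and $|A|=\int_A\omega_0^n$. The ball $B(a)=\{\sum I_j\leq a\}$ has $|B(a)|=a^n$.

\begin{lem}\label{tubes}
Suppose that the Reeb flow is a free circle action of period $P$ on an invariant open set $N$. Then the preimage of any symplectically embedded copy of $D$ in $N/S^1$ is a periodic tube of period $P$ over $D$. In particular, finitely many disjoint periodic tubes fill $N$ up to arbitrarily small volume.
\end{lem}
\begin{proof}
Since $D$ is contractible, the embedding lifts to $e:D\to N$, and $e^*\alpha=\lambda_0+dq$ for a function $q$. If $\phi^t$ is the Reeb flow, the embedding $(\theta,z)\mapsto\phi^{P\theta-q(z)}(e(z))$ pulls $\alpha$ back to $P\,d\theta+\lambda_0$. The last claim follows from the theorems of Darboux and Vitali.
\end{proof}

For a function $H$ on $S^1\times D$ define $X_H$ by $\imath_{X_H}\omega_0=d_zH$, and put
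$$\cS H:=H-d_zH(Y),\qquad Y(z)=z/2.$$

\begin{lem}\label{insert}
Let $\cT=S^1\times D$ be a periodic tube of period $P$ of an admissible form $\alpha$. Let $H$ be supported in the interior of $\cT$, and suppose that $\tau:=P+\cS H$ is positive. Then $\alpha_H:=\alpha+H\,d\theta$ is admissible, and on $\cT$
\begin{equation}\label{reeb}
R_{\alpha_H}=\frac{\partial_\theta+X_H}{\tau},\qquad\alpha_H\wedge(d\alpha_H)^n=\tau\,d\theta\wedge\omega_0^n.
\end{equation}
The return map of $\{0\}\times D$ is the time-one map $\varphi$ of $X_H$, and the closed orbits in $\cT$ have period at least $\min\tau$. Moreover,
\begin{equation}\label{integrals}
\vol(\alpha_H)-\vol(\alpha)=(n+1)\int_{\cT}H\,d\theta\wedge\omega_0^n,\qquad
\Lambda(\alpha_H,\cT)=\int_D\chi(\varphi,z)\,\omega_0^n,
\end{equation}
where $\chi(\varphi,z)$ lists the $n$ largest Lyapunov exponents of $\varphi$ at $z$.
\end{lem}
\begin{proof}
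The kernel of $d\alpha_H=d_zH\wedge d\theta+\omega_0$ is spanned by $\partial_\theta+X_H$. Since $\lambda_0(X_H)=\omega_0(Y,X_H)=-d_zH(Y)$, the form $\alpha_H$ takes the value $\tau$ on this vector. This gives \eqref{reeb} and the claims about the return map and the periods. The forms $\alpha_{rH}$, $0\leq r\leq1$, are all contact forms, so $\alpha_H$ is admissible by Gray's theorem.

The first identity in \eqref{integrals} follows by integration by parts, as $Y$ has divergence $n$. For the second, let $r(z)$ be the return time and $\bar r(z)$ its Birkhoff average. The exponents of the flow along the orbit of $z$ are $\chi(\varphi,z)/\bar r(z)$. This function is $\varphi$-invariant, so
$$\Lambda(\alpha_H,\cT)=\int_D\frac{\chi(\varphi,\cdot)}{\bar r}\,r\,\omega_0^n=\int_D\chi(\varphi,\cdot)\,\omega_0^n.\qedhere$$
\end{proof}

We say that $\alpha_H$ is obtained by \textit{inserting} $H$. The simplest case is that of a smoothed cone.

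\begin{lem}\label{conelem}
Consider a periodic tube of period $P$ over $B(a)$. Let $0<\eta<a/2$, $a'=a-\eta$ and $\kappa>-P/a'$. Put $I=\sum I_j$, and let $c$ be a convex function of $I$ that equals $\max\{a'-I,0\}$ for $|I-a'|\geq\eta/2$. Then $\kappa c$ can be inserted, and the following hold.
\begin{enumerate}[label={\rm(c\arabic*)}]
\item\label{c1} The function $\tau$ lies between $P$ and $P+\kappa a'$.
\item\label{c2} On $B(a-2\eta)$ we have $\tau=P+\kappa a'$ and $\varphi(z)=e^{2\pi i\kappa}z$.
\item\label{c3} The topological entropy and all Lyapunov exponents vanish on the tube.
\end{enumerate}
The volume changes by $\kappa$ times a positive constant.
\end{lem}
\begin{proof}
The function $\cS c=c-Ic'$ has derivative $-Ic''\leq0$. It equals $a'$ on $B(a-2\eta)$ and $0$ near $\partial B(a)$. The return map is $z\mapsto e^{-2\pi i\kappa c'(I)}z$. It is an isometry on each level of $I$, and the differentials of its iterates grow at most linearly. The last claim follows from \eqref{integrals}.
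\end{proof}

Finally we need the following consequence of symplectic folding.

\begin{thm}[Schlenk {\cite[Theorem 3]{Sch}}]\label{schlenk}
For every $\delta>0$ there is a closed polydisc $D$ with $|D|\geq1-\delta$ that embeds symplectically into the interior of $B(1)$.
\end{thm}

\section{Proofs of the key propositions}

\textbf{A form with small volume, small entropy and long orbits.}
We prove Proposition \ref{collapse} by induction on $n$. Fix $F,\lambda,\psi$ as in Theorem \ref{giroux}. Multiplying a form by $r>0$ multiplies its systole by $r$, its entropy by $1/r$ and its volume by $r^{n+1}$. It is therefore enough to find a constant $C$ and admissible forms of arbitrarily small volume that have a periodic tube and satisfy
\begin{equation}\label{goal}
\Tmin\geq1/2,\qquad\htop\leq C.
\end{equation}

Define a compactly supported vector field $Z$ on $F$ by $\imath_Zd\lambda=\psi^*\lambda-\lambda$. For the form \eqref{torus} one computes
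$$R_\alpha=\frac{\partial_x-\nu'Z}{1-s\nu'\lambda(Z)},\qquad
\alpha\wedge(d\alpha)^n=s^n\big(1-s\nu'\lambda(Z)\big)\,dx\wedge(d\lambda)^n.$$
For small $s$ the denominator lies in $[1/2,2]$, and so does the return time to a page. The return map is the restriction of a compactly supported diffeomorphism of $F$ that does not depend on $s,\sigma,\rho_0$ or $g$. Hence \eqref{goal} holds on the mapping torus, with a constant $C\geq1$ independent of these choices. Once $\sigma$ and $\rho_0$ are fixed, the volume of the mapping torus tends to $0$ with $s$.

For the form \eqref{cap} put $\Delta=g+(1-I)g'$. Then
$$R_\alpha=\frac{\partial_x+g'R_\sigma}{\Delta},\qquad
\alpha\wedge(d\alpha)^n=n\Delta\,(1-I)^{n-1}dI\wedge dx\wedge\sigma\wedge(d\sigma)^{n-1},$$
and $R_\alpha=R_\sigma$ on the binding $\{I=0\}$. Since $\Delta'=(1-I)g''\leq0$, we have $1\leq\Delta\leq2$. Concavity gives $g\geq Ig'$ and hence $0\leq g'/\Delta\leq1$. On each level of $I$ the flow is thus the product of a rotation with the Reeb flow of $\sigma$, run at a constant speed of at most $1$. Therefore on $\mathbb D\times K$ we have
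\begin{equation}\label{capest}
\Tmin\geq\min\{1,\Tmin(\sigma)\},\qquad\htop\leq\htop(\sigma),\qquad\vol\leq2\,\vol(\sigma).
\end{equation}
On $N_1=\{1/2+\eta<I<1-s\rho_0\}$ the flow is a free circle action of period $1$. So $N_1$ contains a periodic tube by Lemma \ref{tubes}.

If $n\geq2$, the induction hypothesis, applied to each component of $K$, gives $\sigma$ with $\Tmin(\sigma)\geq1$, $\htop(\sigma)\leq1$ and arbitrarily small volume. By \eqref{capest} this completes the inductive step. For $n=1$ we need a plug, for which we follow the idea of \cite{ABHS1,ABHS2}.

\begin{lem}\label{plug}
Let $n=1$ and let $\cT$ be a periodic tube of period $P\geq1$. By finitely many insertions we can make the volume of $\cT$ arbitrarily small, so that the flow on $\cT$ has zero topological entropy and no period smaller than $1$.
\end{lem}
\begin{proof}
Let $B(a)$ be the base of $\cT$. Apply Lemma \ref{conelem} with $\kappa=1/m$, where $m$ is a large integer. Then $P\leq\tau\leq P+a$. The part of $\cT$ over $B(a)\setminus B(a-2\eta)$ has volume at most $2\eta(P+a)$, which we make small. Over the interior of $B(a-2\eta)\setminus\{0\}$ the flow is a free circle action of period $P'=mP+a'\geq m$. By Lemma \ref{tubes} we fill this set, up to a small volume, with disjoint periodic tubes of period $P'$ over balls $B(a_i)$. Comparing volumes gives $\sum a_i\leq a(P+a)/m$.

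In the $i$-th tube apply Lemma \ref{conelem} with a small $\eta_i$ and with $\kappa_i(a_i-\eta_i)=1-P'$. By \ref{c1} and \ref{c2} its periods are then at least $1$ and its volume is at most $a_i+2\eta_iP'$. The sum of these volumes is as small as we wish. The entropy vanishes by \ref{c3}.
\end{proof}

Now let $n=1$ and choose $\sigma$ with integral $1$ over each component of $K$. Then \eqref{goal} holds by \eqref{capest}. On $N_2=\{0<I<1/2-\eta\}$ we have $R_\alpha=\frac12\partial_x+R_\sigma$, which generates a free circle action of period $2$. For small $\eta$ and $s$ the complement of $N_1\cup N_2$ has small volume. We fill $N_1\cup N_2$, up to a small volume, with disjoint periodic tubes, one of which has small volume. We keep that one and apply Lemma \ref{plug} to the others. This proves Proposition \ref{collapse}.\qed

\medskip
\textbf{A map of the disc.}
The next lemma is a form of the blow-up construction in \cite{BT}, see also \cite{K79,Pr}. Put $\ell=\log(3+2\sqrt2)$.

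\begin{lem}\label{disc}
For every $\delta>0$ there is a function $H_*$ on $S^1\times\C$, with compact support in $\{\pi|z|^2<1\}$, whose time-one map $f$ has the following properties.
\begin{enumerate}[label={\rm(d\arabic*)}]
\item\label{d1} $\htop(f)\leq\ell$.
\item\label{d2} There is an invariant open set $O\subset\{\pi|z|^2<1\}$ of area greater than $1-\delta$ on which $f$ is mixing and has Lyapunov exponents $\pm\ell$ almost everywhere.
\end{enumerate}
\end{lem}
\begin{proof}
The matrix $L=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ has eigenvalues $e^{\pm\ell}$. As a map of $\R^2/\Z^2$ it fixes the four points of $\frac12\Z^2/\Z^2$. Let $O$ be the quotient of their complement by $\pm1$. This is a sphere with four punctures, on which $L$ induces a mixing area preserving map.

In orthonormal eigencoordinates $(x,y)$ near each of the four points, $L$ is the time-one map of the Hamiltonian $\ell xy$. Near the corresponding puncture we use the coordinates $r=(x^2+y^2)/4>0$ and $\vartheta=2\arg(x+iy)$. In these the area form is $dr\wedge d\vartheta$ and the Hamiltonian is $2\ell r\sin\vartheta$. Both expressions extend smoothly to $r\leq0$. At each puncture we attach the disc $\{-r_0\leq r\leq0\}$ with centre $r=-r_0$, and we cut the Hamiltonian off so that it vanishes near the centre and is unchanged near $r=0$. The circle $r=0$ is invariant under its flow. Hence the time-one maps on the four discs fit together with $L$ to a smooth area preserving diffeomorphism $f$ of a sphere, equal to the identity near the four centres. For small $r_0$ the set $O$ occupies more than the fraction $1-\delta$ of the area.

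Remove one centre and normalize the area. By Moser's theorem we may regard $f$ as a compactly supported area preserving diffeomorphism of the open disc of area $1$. The group of these is connected by the theorems of Smale and Moser, so $f$ is generated by a compactly supported Hamiltonian. We make it periodic by reparametrizing time.

For almost every point of $O$ the exponents can be computed along the times of return to a compact subset of $O$, on which the smooth metric and the flat metric are comparable. This proves \ref{d2}. An ergodic measure carried by $O$ is a factor of an $L$-invariant measure, so its entropy is at most $\ell$. Any other ergodic measure is carried by one of the attached discs. There $f$ is the time-one map of a flow on a surface and has zero entropy \cite{Yo}. This proves \ref{d1}.
\end{proof}

\textbf{A long tube over a small polydisc.}
We start the proof of Proposition \ref{block}. We assume $\delta<1/4$ and prove the estimates with errors $O(\delta)$, where the implied constants depend only on $n,u$ and $v$. Since $\delta$ is arbitrary, this suffices.

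Fix $H_*$ as in Lemma \ref{disc}. For $m\in[0,1]$ let $f_m$ be the time-one map of $mH_*$. Choose $C_*\geq\ell$ with $\|Df_m\|\leq e^{C_*}$ for all $m$. Ruelle's inequality and the variational principle give
\begin{equation}\label{crude}
\htop(f_m)\leq C_*.
\end{equation}
Put $A=2^{n-1}C_*/(\delta\ell)$. Choose $1<p<q<1+\delta$ with $q-p<1/(4A)$, and non-increasing functions $\beta,\gamma:[0,\infty)\to[0,1]$ such that
\begin{enumerate}[label={\rm(f\arabic*)}]
\item\label{f1} $\beta=1$ on $[0,p]$ and $\beta=0$ on $[q,\infty)$;
\item\label{f2} $\gamma=1$ on $[0,1]$ and ${\rm supp}\,\gamma\subset[0,1+\delta)$;
\item\label{f3} $\gamma\geq1/2$ on $[0,q]$ and $\gamma'\leq-A$ on $[p,q]$.
\end{enumerate}
Fix also a polydisc as in Theorem \ref{schlenk}. The parameter $w>0$ below will be small in terms of all these choices and of $\cT$.

Apply Lemma \ref{conelem} to the subtube $S^1\times B(w)\subset\cT$, with $\eta=\delta w$ and with the integer $\kappa=\lfloor v/w^{n+1}\rfloor$. By \ref{c2}, over the interior of $B((1-2\delta)w)$ the new flow is a free circle action of period
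$$P=T_0+\kappa(1-\delta)w,$$
and its orbit space is this open ball. As $w\to0$ we have $P\to\infty$ and $Pw^n\to(1-\delta)v$. By \ref{c1}, \ref{c2} and \eqref{reeb}, the volume has increased by $v+O(\delta)$ if $w$ is small.

We rescale the fixed polydisc and apply Lemma \ref{tubes}. This gives a periodic tube $\cT'\subset\cT$ of period $P$ over a polydisc that we write as
$$D=\{J_1,\dots,J_n\leq1+\delta\},\qquad J_j=I_j/a_j.$$
The numbers $a_j$ tend to $0$ with $w$, and for small $w$
\begin{equation}\label{PD}
P\,|D|=v+O(\delta).
\end{equation}
All further changes take place in $\cT'$. On the closure of $\cT\setminus\cT'$ the entropy and the exponents vanish, and the periods are at least $T_0$.

\medskip
\textbf{The Hamiltonian and its return time.}
Put $k_j=\lfloor Pu_j/\ell\rfloor$ and
$$H_j(\theta,z_j)=a_jk_j\,H_*\big(k_j\theta,\,z_j/\sqrt{a_j}\big).$$
The time-one map of $mH_j$ is conjugate to $f_m^{k_j}$ by a dilation. Define
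$$H=\sum_{j=1}^nH_j(\theta,z_j)\prod_{i\neq j}\beta(J_i),\qquad G=\prod_{i=1}^n\gamma(J_i),\qquad Q=\delta P\,G+H.$$
These functions are supported in the interior of $\cT'$. Both $|H|$ and $|\cS H|$ are bounded by $C'\sum a_jk_j$, where $C'$ depends only on $n$, $H_*$ and $\beta$. As $k_j\leq P|u|/\ell$ and $a_j\to0$, for small $w$ we have
\begin{equation}\label{smallH}
|H|\leq\delta P,\qquad|\cS H|\leq\delta P.
\end{equation}
Next,
$$\cS G=G-\sum_{i=1}^nJ_i\gamma'(J_i)\prod_{j\neq i}\gamma(J_j)\geq0.$$
This equals $1$ where all $J_i\leq1$. By \ref{f3} it is at least $2^{1-n}A$ on the cut-off region
$$W=\{p\leq\max_iJ_i\leq q\}.$$
Hence $\tau=P+\cS Q$ satisfies
\begin{align}
\tau&\geq(1-\delta)P&&\text{on }\cT',\label{tau1}\\
P\leq\tau&\leq(1+2\delta)P&&\text{where all }J_i\leq1,\label{tau2}\\
\tau&\geq PC_*/\ell&&\text{on }S^1\times W.\label{tau3}
\end{align}

For $t\in[1/2,1]$ put $Q_t(\theta,z)=t\,Q(\theta,z/\sqrt t)$, extended by zero. The function $\tau_t=P+\cS Q_t$ equals $P$ outside $S^1\times\sqrt t\,D$, and
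\begin{equation}\label{taut}
\tau_t(\theta,\sqrt t\,z)=t\,\tau(\theta,z)+(1-t)P.
\end{equation}
In particular $\tau_t\geq(1-\delta)P\geq T_0$ for small $w$. We define $\alpha_t$ by inserting $Q_t$ into $\cT'$. Since $|Q_t|\leq2\delta P$, this changes the volume by $O(\delta)$, by \eqref{integrals} and \eqref{PD}. This proves \ref{b1}.

\medskip
\textbf{The topological entropy.}
Let $\varphi$ be the time-one map of $Q$. Near the set $\{J_i\geq1\}$ the function $H_i$ vanishes, so $Q$ does not depend on $\arg z_i$ there. Hence the functions $\max\{J_i,1\}$ are first integrals of $X_Q$. Their joint levels in $D$ are the compact sets
$$E=\{J_i=c_i\text{ for }i\in S,\quad J_j\leq1\text{ for }j\notin S\},$$
where $S\subset\{1,\dots,n\}$ and $c_i>1$. It suffices to bound the entropy of the flow on each $S^1\times E$.

Fix $E$ and put $m=\prod_{i\in S}\beta(c_i)$. Both $\beta$ and $\gamma$ equal $1$ on $[0,1]$. So on $E$ each coordinate $z_j$ with $j\notin S$ follows the Hamiltonian flow of $mH_j$. Each angle $\arg z_i$ with $i\in S$ moves at a speed that depends only on $\theta$ and on the $z_j$ with $j\notin S$. Thus $\varphi|_E$ is conjugate to a skew product over $\prod_{j\notin S}f_m^{k_j}$ whose fibre maps are translations of a torus. By Bowen's inequality \cite[Theorem 17]{Bo},
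$$\htop(\varphi|_E)\leq\sum_{j\notin S}k_j\,\htop(f_m)\leq\frac{P|u|}{\ell}\,\htop(f_m).$$
There are three cases.
\begin{itemize}
\item If $m=0$, then $f_m={\rm id}$ and the entropy vanishes.
\item If $m=1$, then \ref{d1} and \eqref{tau1} give $\htop(\alpha_1,S^1\times E)\leq|u|/(1-\delta)$.
\item If $0<m<1$, then by \ref{f1} every $c_i$ is smaller than $q$ and some $c_i$ is larger than $p$. So $E\subset W$, and \eqref{crude} and \eqref{tau3} give $\htop(\alpha_1,S^1\times E)\leq|u|$.
\end{itemize}
We conclude that
\begin{equation}\label{entbound}
\htop(\alpha_1,\cT)\leq\frac{|u|}{1-\delta}.
\end{equation}

The dilation $z\mapsto\sqrt t\,z$ carries $X_Q$ to $X_{Q_t}$. By \eqref{taut}, the return time of $\alpha_t$ at $\sqrt t\,z$ is at least half the return time of $\alpha_1$ at $z$. By Abramov's formula, $\htop(\alpha_t,\cT)\leq2\,\htop(\alpha_1,\cT)$. This proves \ref{b2}.

\medskip
\textbf{The Lyapunov exponents.}
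Let $U$ be the union of the orbits of $\alpha_1$ through $\{0\}\times O'$, where
$$O'=\sqrt{a_1}\,O\times\dots\times\sqrt{a_n}\,O.$$
The set $U$ is open, invariant and contained in $\{J_1,\dots,J_n<1\}$. On $O'$ the return map is conjugate to $f^{k_1}\times\dots\times f^{k_n}$. By \ref{d2} its exponents are $\pm k_j\ell$ almost everywhere. By \eqref{tau2} the return time lies in $[P,(1+2\delta)P]$, and $k_j\ell/P\to u_j$ as $w\to0$. So for small $w$ we have $\chi(x)=u+O(\delta)$ almost everywhere on $U$. Also $|O'|\geq\big(\frac{1-\delta}{1+\delta}\big)^n|D|$, so \eqref{PD} and \eqref{tau2} give $\vol(U)=v+O(\delta)$.

If $u_n>0$, then all $k_j\geq1$ for small $w$. The return map on $O'$ is then a product of mixing maps. It is therefore ergodic, and so is its suspension. This proves \ref{b4}.

The tube $\cT'$ has volume $v+O(\delta)$ with respect to $\alpha_1$, so $\cT'\setminus U$ has volume $O(\delta)$. By \eqref{pesin} and \eqref{entbound}, $\Lambda(\alpha_1,\cT'\setminus U)=O(\delta)$. Since the exponents vanish on $\cT\setminus\cT'$, we obtain
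$$\Lambda(\alpha_1,\cT)=vu+O(\delta).$$
Finally, the return map of $\alpha_t$ in $\cT'$ is the identity outside $\sqrt t\,D$, and on $\sqrt t\,D$ it is conjugate to $\varphi$ by the dilation. The dilation multiplies $\omega_0^n$ by $t^n$. The second identity in \eqref{integrals} therefore gives $\Lambda(\alpha_t,\cT)=t^n\Lambda(\alpha_1,\cT)$. This proves \ref{b3} and completes the proof of Proposition \ref{block}.\qed

\end{document}
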